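\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Zakharov--Schulman systems]
{The Non-elliptic Zakharov--Schulman Systems with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper deals with the initial value problem (IVP) for the Zakharov--Schulman systems
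\begin{equation}
\label{zs}
\begin{cases}
i\partial_tu+\LL_1u=\varphi u,\\
\LL_2\varphi=\LL_3|u|^2,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $x\in\rr^n$, $n\geq2$, $t>0$, and $\LL_1=P(\nabla)$, $\LL_2=Q(\nabla)$, $\LL_3=R(\nabla)$ are given by real quadratic forms, with $P$ and $Q$ non-degenerate.

We want to decide when \eqref{zs} is locally well posed for data of arbitrary size.

These systems were introduced in \cite{ZaSc} to describe the interaction of a high frequency wave with an acoustic one. For $n=2$ they include the Davey--Stewartson systems \cite{DaSt},
\begin{equation}
\label{ds}
\LL_1=c_0\partial_1^2+\partial_2^2,\qquad \LL_2=\partial_1^2+c_3\partial_2^2,\qquad
\LL_3=c_1\LL_2+c_2\partial_1^2.
\end{equation}

If $\LL_2$ is elliptic, the operator $G=\LL_3\LL_2^{-1}$ has order zero and the local theory resembles that of the cubic Schr\"odinger equation, see Ghidaglia and Saut \cite{GhSa} and Oliveira, Panthee and Silva \cite{OlPaSi}. Our subject is the non-elliptic case, in which $G$ loses one derivative.

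Let us recall what is known in that case. Linares and Ponce \cite{LiPo} recovered the lost derivative from the smoothing effect of $e^{it\LL_1}$. They obtained local wellposedness for small data in weighted Sobolev spaces for the elliptic--hyperbolic and the hyperbolic--hyperbolic systems, that is, for \eqref{ds} with $(c_0,c_3)=(1,-1)$ and $(-1,-1)$. Further results for small or analytic data are due to Hayashi and Saut \cite{HaSa}, Hayashi \cite{Ha1} and Chihara \cite{Ch}. The general system \eqref{zs} was treated, for small data, by Kenig, Ponce and Vega \cite{KePoVe2}. Hayashi \cite{Ha2} removed the restriction on the size for the elliptic--hyperbolic system in the plane. We know of no result for large data of finite regularity when $n\geq3$, nor for the hyperbolic--hyperbolic system of \cite{LiPo}.

The situation is quite different for local nonlinearities $F(u,\bar u,\nabla u,\nabla\bar u)$. There the smallness assumption of \cite{KePoVe1} was removed in \cite{KePoVe3} for every non-degenerate $\LL_1$. Kenig, Ponce, Rolvung and Vega \cite{KePoRoVe1}, \cite{KePoRoVe2} then reached the quasilinear equations, and Pineau and Taylor \cite{PiTa} later lowered the regularity. In \cite{KePoRoVe2} the coefficients are frozen at $t=0$, and the equation is conjugated by an integrating factor. This factor only has to make the first order terms small, since the smoothing effect absorbs what is left. Its symbol is even in $\xi$, so that it acts in the same way on $u$ and on $\bar u$. It belongs to a class of symbols which depend on the projection of $x$ onto the hyperplane orthogonal to the group velocity $\nabla P(\xi)$.

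To see what this method can give for \eqref{zs}, we differentiate the equation and freeze its coefficients at the datum $q$. The principal part is
\begin{equation}
\label{frozen}
i\partial_tU+\LL_1U=qG(\bar qU+q\bar U).
\end{equation}
The loss of derivatives occurs at frequencies close to a direction $\omega$ with $Q(\omega)=0$. There $U$ and $\bar U$ travel in the directions $\pm\nabla P(\omega)$, while $G$ integrates along $\nabla Q(\omega)$. Suppose that this integration is one-sided, and that there is a vector $\nu$ with
\begin{equation}
\label{nu}
\nu\cdot\nabla P(\omega)=0,\qquad \nu\cdot\nabla Q(\omega)>0.
\end{equation}
Then
\begin{equation}
\label{k}
k(x)=\exp(-L\arctan(\nu\cdot x))
\end{equation}
is a factor of the kind just described. It commutes with the motion of both $U$ and $\bar U$, and it divides the size of the nonlocal term by $L$. When \eqref{nu} has no solution we shall see that a true obstruction may appear, and we shall identify it exactly.

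The form $Q$ will always be indefinite, and $\LL_2$ will be inverted in one of the following two ways. We write $D=-i\nabla$ and $J=(1-\Delta)^{1/2}$.

(C) \underline{Causal inverse.} Here $Q(\xi)=\xi_1^2-|\xi'|^2$, with $\xi=(\xi_1,\xi')$, and
\begin{equation}
\label{causal}
\LL_2^{-1}f(x_1,\cdot)=\int_{-\infty}^{x_1}\frac{\sin((x_1-y_1)|D'|)}{|D'|}f(y_1,\cdot)\,dy_1.
\end{equation}
Up to a sign and a linear change of variables this covers every hyperbolic $\LL_2$, hence every non-elliptic one if $n=2,3$. For $n=2$ it is, up to a reflection, the radiation condition of \cite{LiPo}.

(PV) \underline{Principal value.} Here $n\geq3$, $Q$ has any indefinite signature, and $\LL_2^{-1}$ has the symbol $\mathrm{p.v.}\,1/(-Q)$.

In both cases $G$ preserves real functions, and \eqref{zs} reads
\begin{equation}
\label{eq}
i\partial_tu=P(D)u+uG|u|^2,\qquad u(0)=u_0.
\end{equation}
We fix an integer $N\geq12(n+3)$ and an even integer $s>N$, and set
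$$
\HH=H^s(\rr^n)\cap L^2(\jx^{2N}dx).
$$
By a \emph{solution} on $[0,T]$ we mean a function in $L^\infty([0,T]:\HH)\cap C([0,T]:L^2)$ which satisfies \eqref{eq} in the sense of distributions. A datum is \emph{solvable} if it has a solution for some $T>0$. We say that the IVP is \emph{locally well posed at} $q\in\HH$ if there are $T>0$ and a neighborhood of $q$ in which every datum has a unique solution on $[0,T]$, this solution satisfies
\begin{equation}
\label{class}
u\in C([0,T]:\HH),\qquad \jx^{-1}J^{s+1/2}u\in L^2(\rr^n\times[0,T]),
\end{equation}
and the map $u_0\mapsto u$ is Lipschitz into the class \eqref{class}.

Let $\Omega$ be the set of unit vectors $\omega$ with $Q(\omega)=0$. In case (C) we also require $\omega_1>0$. We call $\omega\in\Omega$ \emph{resonant} if $R(\omega)\neq0$ and $\nabla P(\omega)$ is parallel to $\nabla Q(\omega)$. Then $P(\omega)=0$ by Euler's identity, and we put
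$$
\kappa(\omega)=\frac{R(\omega)}{\nabla P(\omega)\cdot\nabla Q(\omega)}.
$$

Our first theorem lists the systems for which no restriction on the data is needed.

\begin{theorem}
\label{A}
Assume (C). The IVP \eqref{eq} is locally well posed at every $q\in\HH$ if and only if one of the following conditions holds:

(i) there is no resonant direction;

(ii) $\kappa(\omega)>0$ for every resonant $\omega$, and either $n=2$ or $P$ is a multiple of $Q$.
\end{theorem}

For the remaining systems we can tell exactly which data are good. Given $\omega\in\Omega$, let $B(\omega)\subset\rr\cup\{\infty\}$ be the set of all limits
\begin{equation}
\label{beta}
\beta=\lim_{j\to\infty}\frac{2P(\zeta_j)}{|\nabla P(\zeta_j)|},\quad\text{where}\quad
Q(\zeta_j)=0,\;\;|\zeta_j|\to\infty,\;\;\frac{\zeta_j}{|\zeta_j|}\to\omega.
\end{equation}
For $q\in L^1(\rr)$, real $\kappa\neq0$ and $\re\mu\geq0$, consider on the line the system
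\begin{equation}
\label{ode}
v'=-(\mu+i\beta)v+\kappa q\psi,\qquad w'=\mu w+\kappa\bar q\psi,\qquad \psi'=\bar qv+qw.
\end{equation}
If $\beta=\infty$, the equation for $v$ is replaced, here and below, by $v=0$. There is exactly one solution, the Jost solution, with $e^{-\mu r}(v,w,\psi)(r)\to(0,1,0)$ as $r\to-\infty$. With it we define
$$
d_\beta(\mu;q)=\lim_{r\to+\infty}e^{-\mu r}w(r).
$$

\begin{definition}
Let $q\in\HH$. Consider the functions $d_\beta(\,\cdot\,;q_\Gamma)$, where $\omega$ is resonant, $\kappa=\kappa(\omega)$, $\beta\in B(\omega)$, and
$$
q_\Gamma(r)=q\Bigl(x_0+r\frac{\nabla Q(\omega)}{|\nabla Q(\omega)|}\Bigr)
$$
is the restriction of $q$ to a line $\Gamma$ parallel to $\nabla Q(\omega)$. We call $q$ stable if none of them vanishes in $\re\mu\geq0$, and unstable if one of them has a zero in $\re\mu>0$.
\end{definition}

\begin{theorem}
\label{B}
Assume (C). For $q\in\HH$ the following are equivalent:

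(a) the IVP \eqref{eq} is locally well posed at $q$;

(b) all data in some neighborhood of $q$ are solvable;

(c) $q$ is stable.

\noindent Moreover, the unstable data form an open set whose closure is the complement of the set of stable data. The solvable data in this closure form a set of first category in $\HH$.
\end{theorem}

In the plane, and for proportional $\LL_1,\LL_2$, the criterion reduces to the spectral problem of Zakharov and Shabat \cite{ZaSh}, although \eqref{zs} need not be integrable.

\begin{corollary}
\label{C}
Assume (C), and that $n=2$ or $P$ is a multiple of $Q$. The IVP \eqref{eq} is locally well posed at $q$ if and only if, for every resonant $\omega$ with $\kappa=\kappa(\omega)<0$ and every line $\Gamma$ parallel to $\nabla Q(\omega)$, the focusing Zakharov--Shabat system
\begin{equation}
\label{zash}
\phi_1'=\sigma\phi_1-\bar p\phi_2,\qquad \phi_2'=-\sigma\phi_2+p\phi_1
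\end{equation}
with $p=\sqrt{|\kappa|/2}\,q_\Gamma$ has neither eigenvalues in $\re\sigma>0$ nor spectral singularities. A sufficient condition is that on all these lines
\begin{equation}
\label{area}
\int_\Gamma|q|\,dr<\frac{\pi}{\sqrt{2|\kappa|}}.
\end{equation}
If $q\geq0$ this condition is also necessary.
\end{corollary}

The last theorem shows that the answer depends on how $\LL_2$ is inverted.

\begin{theorem}
\label{D}
Assume (PV). If $R$ vanishes on $\{P=Q=0\}$, in particular if $\LL_1$ is elliptic, the IVP \eqref{eq} is locally well posed at every $q\in\HH$. If instead $P(\omega)=Q(\omega)=0\neq R(\omega)$ at a point where $\nabla P$ and $\nabla Q$ are linearly independent, there is a non-empty open subset of $\HH$ in which the solvable data form a set of first category.
\end{theorem}

\underline{Remarks.} Condition (i) in Theorem \ref{A} holds for every elliptic $\LL_1$. It is also generic, since a resonant direction produces a multiple root of $\det(P-\lambda Q)$. For $P=\sum p_j\xi_j^2$ it holds as soon as $p_1+p_j\neq0$ for $j\geq2$.

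For the hyperbolic--hyperbolic system, \eqref{ds} with $c_0=c_3=-1$, one finds $\kappa=-c_2/8$. So the smallness assumption of \cite{LiPo} can be removed if and only if $c_2\leq0$. For $c_2>0$ the problem is locally well posed at $q\geq0$ exactly when the integral of $q$ over each line $x_1\pm x_2=\text{const}$ is less than $2\pi/\sqrt{c_2}$.

The values of $s$ and $N$ have not been optimized. The non-existence statements refer to solutions which remain bounded in $\HH$. In case (PV) we leave open the systems for which the set $\{P=Q=0,\;R\neq0\}$ is non-empty and contains only resonant directions.

The main step in the proofs is Lemma \ref{main} in Section 2. It gives the smoothing estimate for \eqref{frozen} under the sole hypothesis that each high frequency limit of that equation is uniquely solvable. We use a factorization of the perturbation, as in Kato \cite{Kt}, and the idea of limit operators, for which see \cite{RaRoSi} and \cite{LiSe}. In Section 3 we solve the nonlinear problem, and we derive a necessary condition by testing with oscillatory data, in the manner of Mizohata \cite{Mi}. The limit problems are studied in Section 4, by means of the factor \eqref{k} and of the system \eqref{ode}. The theorems are deduced in Section 5.

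\section{The linear problem}

This section is devoted to the IVP
\begin{equation}
\label{lin}
\begin{cases}
i\partial_tU=P(D)U+\Lambda_qU+F,\qquad \Lambda_qU=qG(\bar qU+q\bar U),\\
U(0)=U_0.
\end{cases}
\end{equation}

Let $H^{m,l}$ be the space with norm $\|f\|_{m,l}=\|J^m(\jx^lf)\|_2$. Recall that $J^{m'}$ maps $H^{m,l}$ isomorphically onto $H^{m-m',l}$, and that the embedding $H^{m+1,l+1}\subset H^{m,l}$ is compact. For $T\leq1$ we set
$$
\begin{aligned}
X_T&=C([0,T]:L^2)\cap L^2([0,T]:H^{1/2,-1}),\\
Y_T&=L^1([0,T]:L^2)+L^2([0,T]:H^{-1/2,1}).
\end{aligned}
$$

For $\omega\in\Omega$ we always write $a=\nabla P(\omega)$ and $b=\nabla Q(\omega)$. Define
$$
S^\pm_\sigma f(x)=\int_0^\infty e^{-\sigma\tau}f(x\mp\tau a)\,d\tau\quad(\re\sigma\geq0),\qquad S^\pm_\infty=0,
$$
and
$$
Wf(x)=\int_0^\infty f(x-\tau b)\,d\tau\qquad\text{or}\qquad
Wf(x)=\frac12\int_\rr\sgn(\tau)f(x-\tau b)\,d\tau
$$
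in case (C) or (PV) respectively. By the Cauchy--Schwarz inequality on lines, these operators map $H^{0,1}$ to $H^{0,-1}$. We call $(\omega,\sigma_+,\sigma_-)$ \emph{admissible} in two cases: when $\sigma_\pm$ are finite and $\sigma_+-\sigma_-=i|a|\beta$ with $\beta\in B(\omega)$, and when exactly one of them is infinite and $\infty\in B(\omega)$. To such a triple we attach the limit operator
\begin{equation}
\label{Kinf}
K_\infty=R(\omega)\bigl(\bar qS^+_{\sigma_+}q-qS^-_{\sigma_-}\bar q\bigr)W.
\end{equation}

The hypotheses on $q$ are as follows.

(L1) \underline{Regularity and decay.} $q$ belongs to the space $\BB$ of functions of class $C^{n+7}$ with
$$
\|q\|_\BB=\sum_{|\gamma|\leq n+7}\|\jx^{n+2}\partial^\gamma q\|_\infty<\infty.
$$
In particular, multiplication by $q$ maps $H^{m,l}$ to $H^{m,l+4}$ for $|m|\leq n+7$.

(L2) \underline{Solvability of the limit problems.} For each admissible triple, $I-K_\infty$ is invertible on $H^{0,2}$.

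No uniform bound for the inverses is assumed in (L2).

\begin{lemma}
\label{main}
Let $q$ satisfy (L1) and (L2). There is $c_q$ such that for $T\leq1$, $U_0\in L^2$ and $F\in Y_T$ the IVP \eqref{lin} has a unique solution $U\in X_T$, and
\begin{equation}
\label{mainest}
\|U\|_{X_T}\leq c_q(\|U_0\|_2+\|F\|_{Y_T}).
\end{equation}
The same holds, with the constant $2c_q$, if $\Lambda_q$ is replaced by $\Lambda_p$ with $\|p-q\|_\BB$ small enough.
\end{lemma}

We begin with the known estimates for constant coefficients, see \cite{KePoVe1}, \cite{KePoVe2}. Let
$$
\RR^\pm(z)=(\pm iz-P(D))^{-1},\qquad \mathcal DF(t)=-i\int_0^te^{-i(t-t')P(D)}F(t')\,dt'.
$$

\begin{lemma}
\label{free}
For $m\in\rr$, $\re z\geq1$ and $T\leq1$,
\begin{gather}
\label{res}
\|Gf\|_{m-1,-1}+\|\RR^\pm(z)f\|_{m+1,-1}\leq c_m\|f\|_{m,1},\\
\label{sup}
\|Gf\|_\infty\leq c\|f\|_{n+2,n},\\
\label{smooth}
\|e^{-itP(D)}U_0+\mathcal DF\|_{X_T}\leq c(\|U_0\|_2+\|F\|_{Y_T}).
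\end{gather}
\end{lemma}

\begin{proof}
Diagonalize $P$ and take the Fourier transform in the variables other than $x_j$. For $\theta\notin\rr$, the operator $\partial_j(P(D)-\theta)^{-1}$ becomes the convolution with a fixed multiple of $\sgn(x_j)e^{-\lambda|x_j|}$, for some $\lambda$ with $\re\lambda>0$. So it maps $L^1_{x_j}L^2$ to $L^\infty_{x_j}L^2$, and hence $H^{0,1}$ to $H^{0,-1}$, uniformly in $\theta$. The same holds for $Q$. It follows that $\nabla\LL_2^{-1}$ maps $H^{0,1}$ to $H^{0,-1}$ in case (PV), and in case (C) this is read off from \eqref{causal} in the same way. Since $\RR^\pm(z)$ has norm at most $1$ on $L^2$, and all these operators commute with $J$, we get \eqref{res}.

In case (C), formula \eqref{causal} bounds $Gf$ in $L^\infty_{x_1}H^n_{x'}$ by $\nabla f$ in $L^1_{x_1}H^n_{x'}$, which gives \eqref{sup}. In case (PV) we have $Gf=\int_0^\infty\sin(\tau Q(D))R(D)f\,d\tau$. Then \eqref{sup} follows from $n\geq3$ and the dispersive estimate $\|e^{i\tau Q(D)}h\|_\infty\leq c\langle\tau\rangle^{-n/2}(\|h\|_1+\|\hat h\|_1)$.

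The Laplace transform in $t$ turns $\mathcal D$ into $\RR^+(z)$. By \eqref{res} and Plancherel's theorem on $\re z=1$, $\mathcal D$ maps $L^2_tH^{-1/2,1}$ to $L^2_tH^{1/2,-1}$. By the energy identity it also maps this space to $C_tL^2$. Duality gives the estimate for $e^{-itP(D)}$, and Minkowski's inequality gives the one for $F\in L^1_tL^2$.
\end{proof}

From \eqref{res} we obtain
\begin{equation}
\label{tri}
\|p_1G(p_2f)\|_{m-1,1}\leq c\|p_1\|_\BB\|p_2\|_\BB\|f\|_{m,-1},\qquad 0\leq m\leq1.
\end{equation}

Next we translate these operators in frequency. Given $\zeta_j\in\rr^n$ and $z_j$ with $\re z_j\geq1$, let $\lambda_j=\langle\zeta_j\rangle$ and
$$
G_j=\lambda_j^{-1}e^{-i\zeta_j\cdot x}Ge^{i\zeta_j\cdot x},\qquad
\RR_j^\pm=\lambda_je^{-i\zeta_j\cdot x}\RR^\pm(z_j)e^{i\zeta_j\cdot x}.
$$

\begin{proposition}
\label{limits}
For each $m$, the operators $G_j$ and $\RR^\pm_j$ are bounded from $H^{m,2}$ to $H^{m-3,-2}$ uniformly in $j$, and the following limits hold in the operator norm.

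(a) If $\zeta_j$ is bounded and $\re z_j\to\infty$, then $\RR_j^\pm\to0$.

(b) If $|Q(\zeta_j)|/\lambda_j\to\infty$, then $G_j\to0$.

(c) If $Q(\zeta_j)=0$ and $\zeta_j/\lambda_j\to\omega\in\Omega$, then $G_j\to iR(\omega)W$. If moreover $\sigma_j^\pm=(z_j\pm iP(\zeta_j))/\lambda_j\to\sigma_\pm$ in $\cc\cup\{\infty\}$, then $\RR_j^\pm\to\mp iS^\pm_{\sigma_\pm}$.
\end{proposition}

\begin{proof}
The operators $J^{-1}G$ and $J\RR^\pm(z)$ map $H^{0,1}$ to $H^{0,-1}$, and conjugation by $e^{i\zeta_j\cdot x}$ does not change their norms. The symbols $\langle\xi\rangle^{-1}(\langle\xi+\zeta_j\rangle/\lambda_j)^{\pm1}$ and their gradients are uniformly bounded, so they define uniformly bounded multipliers on $H^{0,1}$. Hence $G_j$ and $\RR_j^\pm$ are uniformly bounded from $H^{m-1,1}$ to $H^{m-2,-1}$.

Functions with $\hat f\in C_0^\infty$ are dense in all our spaces. So convergence of the symbols in $\mathcal D'(\rr^n)$ implies weak convergence of the operators between these two spaces. After composing on both sides with compact embeddings, it implies convergence in norm from $H^{m,2}$ to $H^{m-3,-2}$. It is therefore enough to consider the symbols.

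In (a), in (b), and in (c) for an infinite $\sigma_\pm$, the symbols tend to zero locally uniformly. For a finite $\sigma_\pm$, the symbol of $\RR_j^\pm$ is
$$
\mp i\int_0^\infty e^{-\sigma_j^\pm\tau\mp i\tau h_j(\xi)}d\tau,\qquad h_j(\xi)=\frac{P(\xi+\zeta_j)-P(\zeta_j)}{\lambda_j}.
$$
Here $h_j\to a\cdot\xi$ in $C^\infty_{loc}$, and $a\neq0$. If we pair the integrand with a test function, integration by parts in $\xi$ gives the bound $c\langle\tau\rangle^{-2}$ for large $j$. We conclude by dominated convergence.

In case (C) the symbol of $G$ equals $R/(Q-i0)$ for $\xi_1>0$. So on a given compact set, for large $j$, the symbol of $G_j$ is
$$
\frac{iR(\xi+\zeta_j)}{\lambda_j^2}\int_0^\infty e^{-i\tau Q(\xi+\zeta_j)/\lambda_j}d\tau.
$$
In case (PV) one replaces $\int_0^\infty$ by $\frac12\int_\rr\sgn(\tau)$. Since $Q(\xi+\zeta_j)/\lambda_j\to b\cdot\xi$, the same argument applies.
\end{proof}

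Now let
$$
K(z)=\bigl(\bar q\RR^+(z)q+q\RR^-(z)\bar q\bigr)G.
$$
By \eqref{res} this is a bounded holomorphic family of operators on $H^{1/2,2}$ for $\re z>1$.

\begin{proposition}
\label{inverse}
Under (L1) and (L2) there is $\gamma_0>1$ such that $I-K(z)$ is invertible on $H^{1/2,2}$ for $\re z\geq\gamma_0$, with a uniformly bounded inverse.
\end{proposition}

\begin{proof}
Put $A(z)=\jx^2K(z)\jx^{-2}$ and $A_\infty=\jx^2K_\infty\jx^{-2}$.

\underline{Claim.} For each admissible triple, $I-A_\infty$ and $I-A_\infty^*$ are invertible on $H^{-n-6}$.

Let $\tau_y$ be the translation by $y$. It commutes with $S_\sigma^\pm$ and $W$. So by (L1) the map $y\mapsto\tau_yA_\infty\tau_{-y}$ is of class $C^{n+6}$ in the operator norm of $L^2$. By (L2) the same is true with $A_\infty$ replaced by $(I-A_\infty)^{-1}$, and also for the adjoints. An operator $E$ with this property is bounded on $H^{n+6}$, because $\tau_yEf=(\tau_yE\tau_{-y})\tau_yf$. The claim follows by duality.

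Suppose that the proposition fails. An operator is invertible if both it and its adjoint are bounded below. So there are $z_j$ with $\re z_j\to\infty$, and $f_j$, such that
$$
\|f_j\|_{H^m}=1,\qquad \|g_j\|_{H^m}\leq1/j,
$$
where either $m=1/2$ and $g_j=f_j-A(z_j)f_j$ for all $j$, or $m=-1/2$ and $g_j=f_j-A(z_j)^*f_j$ for all $j$.

For $l\geq n$ the integral $\int\langle\zeta\rangle^{2m}\langle\xi-\zeta\rangle^{-2l}d\zeta$ is comparable to $\langle\xi\rangle^{2m}$. Therefore
$$
\int\langle\zeta\rangle^{2m}\|e^{-i\zeta\cdot x}f\|^2_{H^{-l}}\,d\zeta
$$
is comparable to $\|f\|_{H^m}^2$. Comparing these integrals for $l=n$ and $l=n+6$, we find points $\zeta_j$ with
\begin{equation}
\label{select}
\|e^{-i\zeta_j\cdot x}f_j\|_{H^{-n}}+j\|e^{-i\zeta_j\cdot x}g_j\|_{H^{-n}}\leq c\|e^{-i\zeta_j\cdot x}f_j\|_{H^{-n-6}}.
\end{equation}
This inequality remains true, with another $c$, if the $\zeta_j$ are moved by a bounded amount. Since $\overline{A(z)f}=A(\bar z)\bar f$, we may also replace $(f_j,z_j,\zeta_j)$ by $(\bar f_j,\bar z_j,-\zeta_j)$.

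If $|\zeta_j|\to\infty$ and $|Q(\zeta_j)|\leq c\lambda_j$, then $\zeta_j$ stays at a bounded distance from the cone $Q=0$, because $|\nabla Q(\zeta)|$ is comparable to $|\zeta|$. Passing to a subsequence, we may thus assume that we are in one of the cases of Proposition \ref{limits}, with $\sigma_j^\pm$ convergent in case (c). In that case $\sigma_j^+-\sigma_j^-=2iP(\zeta_j)/\lambda_j$, so the triple $(\omega,\sigma_+,\sigma_-)$ is admissible unless $\sigma_+=\sigma_-=\infty$. Hence the operators
$$
A_j=e^{-i\zeta_j\cdot x}A(z_j)e^{i\zeta_j\cdot x}=\jx^2(\bar q\RR_j^+q+q\RR_j^-\bar q)G_j\jx^{-2}
$$
converge to an operator $A_\infty$ which is either zero or as in the claim. The convergence holds in norm from $H^{-n}$ to $H^{-n-6}$, and from $H^{n+6}$ to $H^n$. By duality, $A_j^*\to A_\infty^*$ in norm from $H^{-n}$ to $H^{-n-6}$.

Let $F_j$ be the multiple of $e^{-i\zeta_j\cdot x}f_j$ with norm one in $H^{-n-6}$. By \eqref{select}, $F_j$ is bounded in $H^{-n}$, and one of the sequences $(I-A_\infty)F_j$, $(I-A_\infty^*)F_j$ tends to zero in $H^{-n-6}$. This contradicts the invertibility of these operators.
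\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Let $U^0=e^{-itP(D)}U_0+\mathcal DF$. If $U\in X_T$ solves \eqref{lin}, then $\rho=\bar qU+q\bar U$ belongs to $L^2([0,T]:H^{1/2,2})$ and
\begin{equation}
\label{rho}
U=U^0+\mathcal D(qG\rho),\qquad \rho-\mathcal K\rho=\bar qU^0+q\overline{U^0},
\end{equation}
where
$$
\mathcal K\rho=\bar q\,\mathcal D(qG\rho)+q\,\overline{\mathcal D(qG\bar\rho)}.
$$
Conversely, a real solution $\rho$ of the second equation in \eqref{rho} gives, through the first one, a solution $U\in X_T$ of \eqref{lin}.

On the half line $t>0$, the Laplace transform turns $\mathcal K$ into multiplication by $K(z)$. By Proposition \ref{inverse} and the Paley--Wiener theorem, $I-\mathcal K$ is invertible on $e^{\gamma_0t}L^2(\rr^+:H^{1/2,2})$. Both this operator and its inverse preserve the functions which vanish for $t<T$. Thus $I-\mathcal K$ is invertible on $L^2([0,T]:H^{1/2,2})$, uniformly for $T\leq1$. It commutes with complex conjugation, so the solution $\rho$ is real. Now \eqref{mainest} follows from \eqref{res} and \eqref{smooth}.

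For the last assertion we treat $(\Lambda_p-\Lambda_q)U$ as a source term and iterate, using \eqref{tri} with $m=1/2$.
\end{proof}

\section{The nonlinear problem}

We shall prove a sufficient and a necessary condition for the local solvability of \eqref{eq}. The sufficient one is the following.

\begin{lemma}
\label{suff}
If $q\in\HH$ satisfies (L2), the IVP \eqref{eq} is locally well posed at $q$.
\end{lemma}

To state the necessary one, fix $\omega\in\Omega$ and $\beta\in B(\omega)$. For finite $\beta$ let $\alpha=|a|\beta/2$, and consider
\begin{equation}
\label{model}
\begin{cases}
\partial_\tau v+(a\cdot\nabla+i\alpha)v=R(\omega)\,qW(\bar qv+qw),\\
\partial_\tau w-(a\cdot\nabla+i\alpha)w=-R(\omega)\,\bar qW(\bar qv+qw).
\end{cases}
\end{equation}
For $\beta=\infty$ we keep only the second equation, with $v=0$ and $\alpha=0$. The system acts separately on each translate $\Pi$ of the span of $a$ and $b$, which is a line or a plane. Its generator $\mathcal M_\Pi$ on $L^2(\Pi)$ is the sum of a skew-adjoint operator and a bounded one. We say that $q$ has a \emph{growing mode} if the spectrum of $\mathcal M_\Pi$ meets the open right half plane for some $\omega$, $\beta$ and $\Pi$.

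\begin{lemma}
\label{nec}
Let $\mathcal O\subset\HH$ be an open set of data with growing modes. Then the solvable data in $\overline{\mathcal O}$ form a set of first category.
\end{lemma}

We first collect the estimates for the nonlinearity. By the Sobolev inequality, $\|\partial^\gamma u\|_\BB\leq c\|u\|_{s/2+2n+7,\,n+2}$ for $|\gamma|\leq s/2$. Since
$$
\frac12+\frac{2n+7}s+\frac{n+2}N\leq\frac34,
$$
interpolation between $H^s$, $H^{0,N}$ and $L^2$ gives
\begin{equation}
\label{interp}
\|\partial^\gamma u\|_\BB\leq c\|u\|_\HH^{3/4}\|u\|_2^{1/4},\qquad|\gamma|\leq s/2.
\end{equation}
As $s$ is even, $J^s$ is a differential operator. With $U=J^su$, the Leibniz rule gives
\begin{equation}
\label{leib}
J^s(uG|u|^2)=\Lambda_uU+\mathcal N(u),
\end{equation}
where $\mathcal N(u)$ is a linear combination of terms
$$
\partial^{\gamma_1}u\;G(\partial^{\gamma_2}u\,\partial^{\gamma_3}\bar u),\qquad
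|\gamma_1|+|\gamma_2|+|\gamma_3|\leq s,\quad|\gamma_2|,|\gamma_3|\leq s-1.
$$
Each term comes from a bounded real-trilinear map of $\HH^3$ into $L^2$. If $|\gamma_2|,|\gamma_3|\leq s/2$, this follows from \eqref{sup} and \eqref{interp}. Otherwise one inner factor is in $H^1$, the two other factors are in $\BB$, and we use \eqref{tri} with $m=1$. By \eqref{leib}, \eqref{tri} and \eqref{sup}, the expression $uG|u|^2$ likewise comes from a bounded real-trilinear map of $\HH^3$ into $H^{s-1}\cap H^{0,N}$.

Finally, $e^{-itP(D)}$ is a strongly continuous group on $H^N\cap H^{0,N}$, because $x\,e^{-itP(D)}=e^{-itP(D)}(x+t\nabla P(D))$.

\begin{proof}[Proof of Lemma \ref{suff}]
Let $Z_T$ be the space of $u\in C([0,T]:\HH)$ with $J^su\in X_T$, normed by $\|J^su\|_{X_T}+\sup_t\|u\|_{0,N}$. We shall choose, in this order, $M$ large, $\eta\in(0,1)$ small, $p\in C_0^\infty$ with $\|p-q\|_\HH\leq\eta$, and $T$ small. The set
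$$
\mathcal E=\{u\in Z_T:\ \|u\|_{Z_T}\leq M,\ \sup_t\|u(t)-q\|_2\leq\eta\}
$$
will then contain $e^{-itP(D)}q$. It is complete for the distance
$$
\dist(u_1,u_2)=\|u_1-u_2\|_{Z_T}+\eta^{-1}\sup_t\|u_1-u_2\|_2.
$$
By \eqref{interp}, its elements satisfy
\begin{equation}
\label{close}
\sup_t\|u-p\|_\BB\leq c_M\eta^{1/4},\qquad
\sup_t\|u_1-u_2\|_\BB\leq c\,\eta^{1/4}\dist(u_1,u_2).
\end{equation}

Let $\|u_0-q\|_\HH\leq\eta/2$. For $u\in\mathcal E$ define $\tilde u=J^{-s}\tilde U$, where $\tilde U$ is the solution given by Lemma \ref{main} of
$$
i\partial_t\tilde U=P(D)\tilde U+\Lambda_p\tilde U+(\Lambda_u-\Lambda_p)U+\mathcal N(u),\qquad\tilde U(0)=J^su_0.
$$
From \eqref{mainest}, \eqref{tri} and \eqref{close} we get, with constants independent of $p$ and $\eta$,
$$
\begin{aligned}
\|\tilde U\|_{X_T}&\leq2c_q\|u_0\|_\HH+c_M(\eta^{1/4}+T),\\
\|\tilde U_1-\tilde U_2\|_{X_T}&\leq c_M(\eta^{1/4}+T)\dist(u_1,u_2).
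\end{aligned}
$$
By \eqref{leib} we also have
$$
i\partial_t\tilde u-P(D)\tilde u=J^{-s}\Lambda_p(\tilde U-U)+uG|u|^2.
$$
Since $p\in C_0^\infty$, the operator $J^{-s}\Lambda_p$ maps $L^2$ to $H^{s-1,N}$. So the right hand side is continuous in $t$ with values in $H^N\cap H^{0,N}$, and Duhamel's formula yields
$$
\begin{gathered}
\sup_t\|\tilde u\|_{0,N}\leq c\|u_0\|_\HH+c_{M,p}T,\qquad
\sup_t\|\tilde u-u_0\|_2\leq c_{M,p}T,\\
\sup_t\|\tilde u_1-\tilde u_2\|_{0,N}\leq c_{M,p}T\dist(u_1,u_2).
\end{gathered}
$$
With the choices announced above, $u\mapsto\tilde u$ is a contraction of $\mathcal E$. Its fixed point solves \eqref{eq} and satisfies \eqref{class}. For two different data the estimates for differences acquire the term $c\|u_{0,1}-u_{0,2}\|_\HH$, which gives the Lipschitz dependence.

Let $u'$ be any other solution, and suppose that $u'(t_0)=u(t_0)$. By \eqref{interp}, $u'$ is continuous with values in $\BB$. The difference $h=u'-u$ is in $X_T$ and solves \eqref{lin} with
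$$
F=hG|u'|^2+uG(\bar u'h+u\bar h)-\Lambda_qh.
$$
On $[t_0,t_0+\delta]$ we have $\|F\|_Y\leq(c_M\eta^{1/4}+o(1))\|h\|_X$ as $\delta\to0$. If $\eta$ was chosen small, \eqref{mainest} shows that $h=0$ on this interval for small $\delta$. Uniqueness follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nec}]
For $M\in\zz^+$ let $E_M$ be the set of data which have a solution on $[0,1/M]$ bounded by $M$ in $\HH$. The union of these sets is the set of solvable data, and $\partial\mathcal O$ is nowhere dense. So it suffices to show that an interior point $q$ of $\overline{E_M}$ has no growing mode.

Let the ball of center $q$ and radius $2\epsilon$ lie in $\overline{E_M}$. Fix $\omega$, $\beta$ and a sequence $\zeta_j$ as in \eqref{beta}. For $v_0,w_0\in C_0^\infty$ with $\|v_0\|_2+\|w_0\|_2\leq\epsilon$, the functions
$$
h_j=J^{-s}(e^{i\zeta_j\cdot x}v_0+e^{-i\zeta_j\cdot x}\bar w_0)
$$
satisfy $\|h_j\|_{H^s}\leq\epsilon$ and $\|h_j\|_{0,N}\to0$. Hence there are solutions $u_j$ on $[0,1/M]$, bounded by $M$ in $\HH$, with $\|u_j(0)-q-h_j\|_\HH\to0$. For $0\leq\tau\leq\lambda_j/M$ put
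$$
q_j(\tau)=u_j(\tau/\lambda_j),\qquad v_j=e^{-i\zeta_j\cdot x}J^sq_j,\qquad w_j=e^{-i\zeta_j\cdot x}J^s\bar q_j.
$$
The functions $v_j,w_j$ are bounded by $M$ in $L^2$, and their initial values converge weakly to $v_0,w_0$. Since $\|\partial_tu_j\|_2\leq c_M$, \eqref{interp} shows that $q_j\to q$ in $\BB$, locally uniformly in $\tau$. By \eqref{leib}, up to errors $O(\lambda_j^{-1})$ in $L^2$,
$$
\begin{aligned}
i\partial_\tau v_j&=\lambda_j^{-1}P(D+\zeta_j)v_j+q_jG_j(\bar q_jv_j+q_jw_j),\\
-i\partial_\tau w_j&=\lambda_j^{-1}P(D+\zeta_j)w_j+\bar q_jG_j(\bar q_jv_j+q_jw_j).
\end{aligned}
$$

Let $\alpha_j=P(\zeta_j)/\lambda_j$. If $\beta$ is finite, then $\alpha_j\to\alpha$. By Proposition \ref{limits}, a weak-$*$ limit of $(v_j,w_j)$ solves \eqref{model} for $\tau>0$ with data $(v_0,w_0)$. If $\beta=\infty$, we first multiply $v_j$ and $w_j$ by $e^{-i\alpha_j\tau}$. Then $\alpha_j$ disappears from the second equation and becomes $2\alpha_j$ in the first. Dividing the first equation by $\alpha_j$ we see that $v=0$ in the limit, and we again obtain \eqref{model}.

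Weak solutions of \eqref{model} in $L^\infty_{loc}L^2$ are unique, since the right hand side is bounded on $L^2$. We conclude that the solution operators of \eqref{model} have norm at most $cM/\epsilon$ on $L^2(\rr^n)$ for all $\tau\geq0$. The same bound holds for $e^{\tau\mathcal M_\Pi}$, for almost every $\Pi$. It then holds for every $\Pi$, because the bounded part of $\mathcal M_\Pi$ depends continuously on $\Pi$ in the operator norm. Thus no $\mathcal M_\Pi$ has spectrum in the open right half plane.
\end{proof}

\section{The limit problems}

The purpose of this section is to relate the conditions of Section 3 to the functions $d_\beta$.

\begin{lemma}
\label{link}
Assume (C), and let $q\in\HH$.

(a) If $q$ is stable, it satisfies (L2).

(b) If $q$ is unstable, it has a growing mode.

(c) The set of unstable data is open, and its closure contains every datum which is not stable.
\end{lemma}

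We start with the cases which are settled by the integrating factor.

\begin{proposition}
\label{factor}
For every $q\in\BB$, the operator $I-K_\infty$ is invertible on $H^{0,2}$ in each of the following cases:

(i) (C) holds, and $a,b$ are linearly independent;

(ii) one of $\sigma_\pm$ is infinite, and $a,b$ are linearly independent;

(iii) (C) holds, $\sigma_-=\infty$, and $a$ is a positive multiple of $b$.
\end{proposition}

\begin{proof}
Let $k$ be as in \eqref{k}, and let $T_ef(x)=\int_0^\infty f(x-\tau e)\,d\tau$. If $\nu\cdot e=0$, then $k$ commutes with the translations along $e$. We claim that
\begin{equation}
\label{gain}
\|kT_ek^{-1}f\|_{0,-1}\leq\frac{c}{L}\|f\|_{0,1}\qquad\text{if}\quad\nu\cdot e>0,
\end{equation}
with $c$ depending only on $\nu$ and $e$. Indeed, on a line parallel to $e$ we use the coordinate $y=\nu\cdot x$. The kernel of $\jx^{-1}kT_ek^{-1}\jx^{-1}$ is bounded by a multiple of
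$$
\langle y\rangle^{-1}e^{-L(\arctan y-\arctan y')}\langle y'\rangle^{-1}\mathbf 1_{y'<y}.
$$
The change of variable $\theta=\arctan y$ makes this kernel unitarily equivalent to the convolution with $e^{-L\theta}\mathbf 1_{\theta>0}$ on an interval. That convolution has norm at most $1/L$.

Note that $|S_\sigma^\pm f|\leq T_{\pm a}|f|$, and that $W=T_b$ in case (C). In (i) we take $\nu\cdot a=0<\nu\cdot b$. In (ii) we take $\nu\cdot b=0$ and $\pm\nu\cdot a>0$, the sign being that of the finite $\sigma_\pm$. In (iii) we take $\nu=b$. In each case \eqref{Kinf} and \eqref{gain} show that $kK_\infty k^{-1}$ has norm at most $c\|q\|_\BB^2/L$ on $H^{0,2}$. Since $k$ and $k^{-1}$ are bounded, it suffices to take $L$ large.
\end{proof}

In the next three propositions $q\in L^1(\rr)$. For the Jost solution of \eqref{ode}, the vector $Y=e^{-\mu r}(v,w,\psi)$ is determined by the Volterra system
\begin{equation}
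\label{volt}
\begin{gathered}
Y_1=\kappa\int_{-\infty}^re^{-(2\mu+i\beta)(r-r')}qY_3\,dr',\qquad
Y_2=1+\kappa\int_{-\infty}^r\bar qY_3\,dr',\\
Y_3=\int_{-\infty}^re^{-\mu(r-r')}(\bar qY_1+qY_2)\,dr'.
\end{gathered}
\end{equation}
The exponentials have modulus at most one, so the iteration converges and $|Y|\leq e^{c\|q\|_1}$. Hence $d_\beta(\mu;q)=Y_2(+\infty)$ is continuous in $(\mu,q)$ for $\re\mu\geq0$, and holomorphic in $\re\mu>0$. By dominated convergence, $Y_2$ is continuous in $\mu$ uniformly in $r$, and $Y_2\to1$ uniformly as $\mu\to+\infty$.

\begin{proposition}
\label{evans}
One has $d_\beta(\mu;q)=0$ if and only if there is a non-zero bounded solution of
\begin{equation}
\label{bvp}
\begin{gathered}
v=\kappa\int_{-\infty}^re^{-(\mu+i\beta)(r-r')}q\psi\,dr',\qquad
w=-\kappa\int_r^\infty e^{\mu(r-r')}\bar q\psi\,dr',\\
\psi=\int_{-\infty}^r(\bar qv+qw)\,dr'.
\end{gathered}
\end{equation}
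\end{proposition}

\begin{proof}
Take $r_0>0$ such that $\int_{|r|>r_0}|q|$ is small. On either of the half lines $\pm r\geq r_0$, integrate the equations for $v$ and $\psi$ from the left end, and the equation for $w$ from the right end. The resulting integral operator is a contraction in the supremum norm. It is also a contraction in the supremum norm with the weight $|e^{-\mu r}|$.

Consider the solutions of \eqref{ode} which are bounded near $-\infty$ and satisfy $v,\psi\to0$ there. By the above they are determined by $w(-r_0)$, so they are the multiples of the Jost solution. A bounded solution of \eqref{bvp} is one of them, and it satisfies $e^{-\mu r}w\to0$ at $+\infty$. If it is not zero, then $d_\beta(\mu;q)=0$.

Conversely, let $d_\beta(\mu;q)=0$. On $[r_0,\infty)$ there is a bounded solution of \eqref{ode} which has the same values $v(r_0),\psi(r_0)$ as the Jost solution, and whose component $w$ is given by the formula in \eqref{bvp}. The contraction in the weighted norm shows that the two solutions coincide. So the Jost solution is bounded and satisfies \eqref{bvp}.
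\end{proof}

In the next statement, (a) is the classical relation between \eqref{zash} and its squared eigenfunctions \cite{Ka}, (b) is the usual bound in the defocusing case, and the threshold in (c) is due to Klaus and Shaw \cite{KlSh}. We include the short proofs.

\begin{proposition}
\label{explicit}
(a) $d_0(\mu;q)=d_\infty(\mu;q/\sqrt2)^2$.

(b) If $\kappa>0$, then $|d_\infty(\mu;q)|\geq1$.

(c) Let $\kappa<0$ and $\mathcal A=\sqrt{|\kappa|}\,\|q\|_1$. If $\mathcal A<\pi/2$, then $d_\infty$ has no zero in $\re\mu\geq0$. If $q\geq0$, it vanishes at $\mu=0$ when $\mathcal A=\pi/2$, and at some $\mu>0$ when $\mathcal A>\pi/2$.

(d) If $\kappa>0$ and $\beta\neq0,\infty$, there is $q\in C_0^\infty(\rr)$ with $d_\beta(0;q)=0$.
\end{proposition}

\begin{proof}
(a) Let $(0,w_1,\psi_1)$ be the Jost solution for $\beta=\infty$ and the potential $q/\sqrt2$. Differentiation shows that $e^{-\mu r}(\kappa\psi_1^2,\,w_1^2,\,\sqrt2w_1\psi_1)$ is the Jost solution for $\beta=0$ and $q$.

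For the other parts we multiply $q$ and $\psi$ by $\sqrt{|\kappa|}$, which reduces them to $\kappa=\pm1$.

(b) This follows from $(|Y_2|^2-|Y_3|^2)'=2\re\mu\,|Y_3|^2\geq0$.

(c) As long as $Y_2\neq0$, the quotient $Z=Y_3/Y_2$ satisfies $Z'=-\mu Z+q+\bar qZ^2$, whence $\arctan|Z(r)|\leq\int_{-\infty}^r|q|$. If $\mathcal A<\pi/2$, then $Z$ stays bounded and $Y_2=\exp(-\int_{-\infty}^r\bar qZ)$ stays away from zero.

Now let $q\geq0$. For $\mu=0$ we have $Y_2=\cos\int_{-\infty}^rq$, which settles the case $\mathcal A=\pi/2$. Suppose that $d_\infty$ has no zero in $(0,\infty)$. The set of $\mu>0$ with $\inf_rY_2>0$ is open and contains all large $\mu$. It is also closed in $(0,\infty)$. Indeed, if $Y_2\geq0$, then $Y_3\geq0$ by \eqref{volt}, so $Y_2$ decreases to its limit $d_\infty\neq0$. This set is therefore all of $(0,\infty)$. Letting $\mu\to0$ we get $\cos\int_{-\infty}^rq\geq0$ for all $r$, so $\mathcal A\leq\pi/2$.

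(d) Take a real $\chi\in C_0^\infty$ with $\int\chi=1$, and for $\vartheta_0,\vartheta\in\cc$ let
$$
q(r)=\frac{\vartheta_0}\epsilon\chi\Bigl(\frac r\epsilon\Bigr)+\frac\vartheta\epsilon\chi\Bigl(\frac{r-\pi/|\beta|}\epsilon\Bigr).
$$
Let $\mu=0$ and $\epsilon\to0$. The transfer matrix of \eqref{ode} between the two pulses tends to $\operatorname{diag}(-1,1,1)$. Across a pulse of area $\vartheta$ it tends, locally uniformly in $\vartheta$, to the exponential of
$$
(v,w,\psi)\mapsto(\vartheta\psi,\,\bar\vartheta\psi,\,\bar\vartheta v+\vartheta w).
$$
Write $\vartheta=\sqrt2\,te^{i\theta}$ and $Z=e^{-i\theta}\tanh t$. The map $\vartheta\mapsto Z$ is a homeomorphism of $\cc$ onto the unit disc. The exponential fixes $e^{-i\theta}v-e^{i\theta}w$, and it acts on the pair $((e^{-i\theta}v+e^{i\theta}w)/\sqrt2,\psi)$ as the hyperbolic rotation of angle $2t$. It thus replaces $w$ by
$$
\cosh^2t\,(w+\sqrt2\,\psi Z+vZ^2).
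$$
For $\theta=0$ it sends $(0,1,0)$ to $\cosh^2t\,(Z^2,1,\sqrt2Z)$.

Choose $\vartheta_0$ corresponding to $Z=1/2$. Then $d_\beta(0;q)$, as a function of $\vartheta$, converges locally uniformly to a positive function times $1+Z-Z^2/4$. This polynomial has the simple root $2-2\sqrt2$ in the unit disc. By the stability of the winding number, $d_\beta(0;q)$ vanishes for some $\vartheta$ when $\epsilon$ is small.
\end{proof}

We shall also need to push a zero off the imaginary axis. The second case in the following proof is a second order open mapping argument of a kind familiar in control theory, see \cite{AgSa}.

\begin{proposition}
\label{push}
Suppose that $d_\beta(\mu_0;q)=0$ and $\re\mu_0=0$. There is $g\in C_0^\infty(\rr)$ such that $d_\beta(\,\cdot\,;q+tg)$ has a zero in $\re\mu>0$ for some arbitrarily small $t\in\cc$.
\end{proposition}

\begin{proof}
By Proposition \ref{explicit}(a) we may assume that $\beta\neq0$. It suffices to find $g$ such that $t\mapsto d_\beta(\mu_0;q+tg)$ has a non-zero winding number on every small circle about the origin. On a fixed circle the same is then true with $\mu_0+\epsilon$ in place of $\mu_0$, for small $\epsilon>0$, and this gives a zero inside the circle.

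Let $p=e^{\mu_0r}q$ and $Z=(e^{(\mu_0+i\beta)r}v,\,e^{-\mu_0r}w,\,\psi)$, with $Z_1=0$ if $\beta=\infty$. Then \eqref{ode} becomes
$$
Z_1'=\kappa e^{i\beta r}pZ_3,\qquad Z_2'=\kappa\bar pZ_3,\qquad Z_3'=e^{-i\beta r}\bar pZ_1+pZ_2.
$$
The coefficients are integrable. So the Jost solution has a limit $Z(+\infty)=(v_\infty,0,\psi_\infty)\neq0$, and the transfer matrix from $r'$ to $r$ tends to the identity as $r,r'\to+\infty$.

Replace $\bar p$ by $\bar p+h(\cdot-r_1)$, with $h$ in a finite dimensional complex space $\mathcal F\subset C_0^\infty$. By Duhamel's formula, the new value of $d_\beta$ at $\mu_0$ is
$$
\delta_1(h)+\delta_2(h)+O(\|h\|^3),
$$
where $\delta_1$ is linear and $\delta_2$ is quadratic over $\rr$. As $r_1\to\infty$ we have $\delta_1(h)\to\kappa\psi_\infty\int h$. If $\psi_\infty\neq0$, we take $\int h=1$ and $r_1$ large. The function $t\mapsto\delta_1(th)+O(|t|^2)$ then has winding number $1$ on small circles.

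If $\psi_\infty=0$, then $v_\infty\neq0$ and $\beta$ is finite. As $r_1\to\infty$ in $(2\pi/\beta)\zz$, we have uniformly on the unit sphere of $\mathcal F$
$$
\delta_2(h)\to\delta_*(h)=\kappa v_\infty\iint_{r'<r}h(r)h(r')e^{-i\beta r'}\,dr\,dr'.
$$
For $h=(e^{i\beta r/2}f)'$ with $f\in C_0^\infty$, integration by parts gives
$$
\delta_*(h)=-\frac{i\beta\kappa v_\infty}2\int f^2\,dr.
$$
Let $\mathcal F$ consist of these $h$, with $f$ in the complex span of five real orthonormal functions. Then $\delta_*$ is a non-degenerate complex quadratic form on $\mathcal F\simeq\cc^5$, so it does not vanish identically on any subspace of dimension $3$. By compactness there is $c>0$ such that each of these subspaces contains a unit vector with $|\delta_*|\geq c$.

The set $\{h\in\mathcal F:\delta_1(h)=\delta_1(ih)=0\}$ is a complex subspace of dimension at least $3$. So for large $r_1$ there is a unit vector $h$ with
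$$
\delta_1(th)=0,\qquad|\delta_*(h)|\geq c,\qquad|\delta_2(th)-t^2\delta_*(h)|\leq\frac c2|t|^2
$$
for all $t\in\cc$. The winding number on small circles is then $2$.

In both cases we take $g=e^{-\mu_0r}\bar h(r-r_1)$. The passage from $t$ to $\bar t$ only changes the sign of the winding number.
\end{proof}

\begin{proof}[Proof of Lemma \ref{link}]
Complex conjugation transforms $K_\infty$ into the operator of the same form in which $(a,R(\omega),\sigma_+,\sigma_-)$ is replaced by $(-a,-R(\omega),\bar\sigma_-,\bar\sigma_+)$. Likewise, the substitution $(v,w)\to(\bar w,\bar v)$ replaces $(a,R(\omega))$ by $(-a,-R(\omega))$ in \eqref{model} when $\beta$ is finite. These changes preserve $\kappa$ and $\beta$. We use them to arrange that $a\cdot b>0$ at a resonant $\omega$.

(a) If $R(\omega)=0$, then $K_\infty=0$. By Proposition \ref{factor}(i) and (iii), it only remains to treat a resonant $\omega$, with $a\cdot b>0$ and $\sigma_-$ finite. Put $\mu=\sigma_-/|a|$. Then either $\sigma_+=|a|(\mu+i\beta)$ or $\sigma_+=\beta=\infty$, with $\beta\in B(\omega)$.

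The operator $K_\infty$ acts separately on the lines $\Gamma$ parallel to $b$. On such a line it is given by
$$
K_\Gamma\rho=\bar qv+qw,
$$
where $\psi=\int_{-\infty}^r\rho$, and $v,w$ are defined from $\psi$ by \eqref{bvp}. The kernel of $\jx^2K_\Gamma\jx^{-2}$ is bounded by $c\jx^{-2}\langle x'\rangle^{-2}$. Hence this operator is Hilbert--Schmidt on $L^2(\Gamma)$, depends continuously on $\Gamma$, and tends to zero as $\Gamma$ goes to infinity. Since $q$ is stable, Proposition \ref{evans} shows that $I-K_\Gamma$ is injective on $\jx^{-2}L^2(\Gamma)\subset L^1(\Gamma)$. So it is invertible, with a bound independent of $\Gamma$. This proves (L2).

(b) Let $d_\beta(\mu;q_\Gamma)=0$ with $\re\mu>0$. We first show that $\beta$ may be taken finite. If $\beta=\infty$, there are $\omega_j\to\omega$ in $\Omega$ at which $P$ is non-zero and has a fixed sign. Suitable multiples of the $\omega_j$ show that $B(\omega)$ contains a half line. Moreover $d_{\beta'}\to d_\infty$ pointwise and boundedly as $|\beta'|\to\infty$. To see this, insert the solution for $\beta=\infty$ in the system \eqref{volt} for $\beta'$. The only error is the integral defining $Y_1$, which tends to zero pointwise and boundedly by the Riemann--Lebesgue lemma, and Gronwall's inequality applies. By the theorems of Vitali and Hurwitz, $d_{\beta'}$ has a zero in $\re\mu>0$ for some finite $\beta'\in B(\omega)$.

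So let $\beta$ be finite and $a\cdot b>0$, and take the solution of \eqref{bvp} given by Proposition \ref{evans}. Since $\re\mu>0$ and $q\psi\in L^2$, we have $v,w\in L^2(\Gamma)$, and $(v,w)\neq0$. Comparing \eqref{ode} with \eqref{model}, we see that $(v,w)$ is an eigenfunction of $\mathcal M_\Gamma$ with the eigenvalue $|a|\mu+i\alpha$.

(c) The restriction $q\mapsto q_\Gamma$ is continuous from $\HH$ to $L^1$, and $d_\beta$ does not vanish identically. So the unstable data form an open set, by Hurwitz's theorem. The second assertion follows from Proposition \ref{push}, after extending $g$ from $\Gamma$ to a function in $C_0^\infty(\rr^n)$.
\end{proof}

\section{The proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{B}]
Lemmas \ref{link}(a) and \ref{suff} show that (c) implies (a), and (a) clearly implies (b). Let $\mathcal O$ be the set of unstable data. By Lemmas \ref{link} and \ref{nec}, it is open, and the solvable data in $\overline{\mathcal O}$ form a set of first category. By Baire's theorem, (b) fails at every point of $\overline{\mathcal O}$. This closure contains all data which are not stable, so (b) implies (c). It contains no stable datum, because (c) implies (b).
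\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\omega$ be resonant. If $n=2$, the points $\zeta_j$ in \eqref{beta} are eventually multiples of $\omega$. If $P$ is a multiple of $Q$, it vanishes on the whole cone. In both cases $B(\omega)=\{0\}$.

By Proposition \ref{explicit}(a) and (b), $q$ is stable if and only if $d_\infty(\mu;q_\Gamma/\sqrt2)\neq0$ for $\re\mu\geq0$ on all lines with $\kappa<0$. Let $Y$ solve \eqref{volt} with $\beta=\infty$, $\mu=2\sigma$ and the potential $q_\Gamma/\sqrt2$. Then $\phi=e^{\sigma r}(Y_2,\sqrt{|\kappa|}\,Y_3)$ is the Jost solution of \eqref{zash}. So $d_\infty$ is the reciprocal of the transmission coefficient of \eqref{zash}. Its zeros in $\re\sigma>0$ are the eigenvalues, and its zeros on $\re\sigma=0$ are by definition the spectral singularities. The corollary now follows from Theorem \ref{B} and Proposition \ref{explicit}(c).
\end{proof}

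\begin{proof}[Proof of Theorem \ref{A}]
Under (i) every datum is stable, and Theorem \ref{B} applies. Under (ii) we apply Corollary \ref{C}.

Suppose that both conditions fail. By Theorem \ref{B} it is enough to find a datum which is not stable, and its restriction to one line may be any function in $C_0^\infty$. If $\kappa(\omega)<0$ for some resonant $\omega$, we take $\zeta_j=j\omega$ to see that $0\in B(\omega)$. Then we use Proposition \ref{explicit}(a) and (c).

Otherwise there is a resonant $\omega$ with $\kappa(\omega)>0$, while $n\geq3$ and $P$ is not a multiple of $Q$. A quadratic form which vanishes at $(1,\theta)$ for all $|\theta|=1$ is a multiple of $Q$, as one sees by separating its even and odd parts in $\theta$. So $P$ is a non-zero analytic function on the connected manifold $\Omega$, and there are $\omega_j\to\omega$ in $\Omega$ with $P(\omega_j)\neq0$. The choice $\zeta_j=\omega_j/|P(\omega_j)|$ shows that $B(\omega)$ contains one of the numbers $\pm2/|a|$. We conclude by Proposition \ref{explicit}(d).
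\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $R$ vanishes on $\{P=Q=0\}$, and take an admissible triple with $R(\omega)\neq0$. Then $P(\omega)\neq0$, so $B(\omega)=\{\infty\}$ and one of $\sigma_\pm$ is infinite. The vectors $a,b$ are independent, since $\omega\cdot a\neq0=\omega\cdot b$. By Proposition \ref{factor}(ii), every $q\in\HH$ satisfies (L2), and Lemma \ref{suff} applies.

Now let $\omega\in\Omega$ be as in the second part of the theorem. Then $0\in B(\omega)$. We use coordinates $(r,y)$ on the plane $\Pi=\{ra+yb\}$. Choose $q\in C_0^\infty(\rr^n)$ equal to $f(r)\chi(y)$ on $\Pi$, with $f,\chi\in C_0^\infty(\rr)$ real and non-zero. On $\Pi$ the operator $W$ is the convolution with $\frac12\sgn y$ in the variable $y$. Thus $R(\omega)\chi W\chi$ is a real, compact, skew-adjoint and non-zero operator on $L^2(dy)$. It has an eigenfunction $e(y)$ with an eigenvalue $i\lambda$, $\lambda>0$.

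Let $p=\lambda f^2$. The pair $e(y)(v(r),w(r))$, with $v,w\in L^2$, is an eigenfunction of $\mathcal M_\Pi$ for $\beta=0$, with eigenvalue $\sigma$, provided that
$$
v'=-\sigma v+ip(v+w),\qquad w'=\sigma w+ip(v+w).
$$
The substitution $(w,v)=e^{i\int_0^rp}(\phi_1,i\phi_2)$ turns this system into \eqref{zash}. Choose $f$ with $\int p>\pi/2$. By Proposition \ref{explicit}(c) with $\kappa=-1$, there is $\sigma>0$ for which the Jost solution of \eqref{zash} has $\phi_1=0$ to the right of the support of $p$. It then decays exponentially at both ends, so $\sigma$ is an eigenvalue of $\mathcal M_\Pi$.

It remains to see that this growing mode persists. Let $K_\Pi(\sigma)$ be the operator \eqref{Kinf} with $\sigma_\pm=\sigma$, acting on $\jx^{-2}L^2(\Pi)$. Since $a$ and $b$ are independent, $S_\sigma^+qW$ and $S_\sigma^-\bar qW$ have bounded kernels on $\Pi$, so $K_\Pi(\sigma)$ is Hilbert--Schmidt. It is holomorphic in $\re\sigma>0$ and tends to zero in norm as $\sigma\to+\infty$. By the analytic Fredholm theorem, $I-K_\Pi(\sigma)$ is invertible outside a discrete subset of this half plane. Solving first for $\rho=\bar qv+qw$, we see that $\sigma-\mathcal M_\Pi$ is invertible at the same points.

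Our eigenvalue is therefore an isolated point of the spectrum. Its Riesz projection remains non-zero under small bounded perturbations of $\mathcal M_\Pi$. Hence all data in a neighborhood of $q$ have a growing mode, and Lemma \ref{nec} completes the proof.
\end{proof}

\end{document}
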